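# The lower tail of the KPZ equation at all times and for all initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the variational problem of the weak noise theory gives the one-point lower tail of the KPZ equation at every time $t$ and for every deterministic initial datum, once the depth $\lambda$ is large compared with $\max(t,t^{1/4})$. The estimate is two-sided and non-asymptotic, and its constant is universal. It extends the short-time lower-tail theorem of Lin and Tsai to the optimal range of $(t,\lambda)$. We deduce the quadratic and $\frac52$ laws for general data, with explicit constants for asymptotically parabolic data and for Brownian data. No exact formula is used.

## 1. Introduction

This paper concerns the lower tail of the Kardar–Parisi–Zhang (KPZ) equation
$$\partial_th=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\xi ,$$
driven by spacetime white noise $\xi$ on $(0,\infty)\times\mathbb R$. As usual $h:=\log Z$, where $Z$ solves the Stochastic Heat Equation (SHE)
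$$\partial_tZ=\tfrac12\partial_{xx}Z+\xi Z,\qquad Z(0,\cdot)=Z_0 .$$
Write $p(t,x)$ for the heat kernel. The initial datum $Z_0$ may be any nonnegative measure for which $\mathbb EZ(t,0)=\int p(t,y)Z_0(dy)$ lies in $(0,\infty)$.

For long and finite times, most sharp results concern the narrow wedge $Z_0=\delta_0$ and rest on its exact formula [CG20a, Tsa22, CC22, CCR22]. For a class of other data, including Brownian data, [CG20b] bounds the lower-tail probability from above, without a matching lower bound. Recently Pu [Pu26] found the sharp $\frac52$ law for flat data at fixed time. The upper bound there comes from a comparison between the flat and narrow wedge solutions.

For short times, Lin and Tsai [LT21] proved a Large Deviation Principle (LDP) as $t\to0$ at fixed depth $\lambda$. Its rate is the variational problem of the Weak Noise Theory (WNT). For the narrow wedge they then obtained a quadratic law as $\lambda\to0$ and a $\frac52$ law as $\lambda\to\infty$. The variational problem was analyzed further in [GLLT23, LT22, Tsa23]. In these works the weak noise limit is taken first.

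Here we remove that limit. Set
$$H:=h(t,0)-\log\mathbb EZ(t,0),\qquad \tau:=\max(t,t^{1/4}).$$
Let $B$ be a Brownian bridge on $[0,t]$ with $B(t)=0$, whose starting point has law proportional to $p(t,y)Z_0(dy)$. Write $\mathbf E$ for expectation over $B$, and $m(s,\cdot)$ for the density of $B(s)$. Let $L^2_+$ be the set of nonnegative functions in $L^2([0,t]\times\mathbb R)$, with norm $\|\cdot\|$. For a path $\gamma$, put $w[\gamma]:=\int w(s,\gamma(s))\,ds$, integrated over the domain of $\gamma$. The WNT rate is
$$\Phi(\lambda):=\inf\big\{\tfrac12\|w\|^2: w\in L^2_+,\ \mathsf Z(w)\le e^{-\lambda}\big\},\qquad \mathsf Z(w):=\mathbf Ee^{-w[B]}. \tag{1.1}$$
It depends on $t$ and $Z_0$, and it vanishes for $\lambda\le0$.

Limits below are taken along sequences $(t,\lambda,Z_0)$ in which all three entries may vary. When $\lambda\to\infty$, we say that the data have **profile** $g:\mathbb R\to[-\infty,\infty)$ if $B(0)/\sqrt{\lambda t}$ satisfies an LDP with speed $\lambda$ and good rate function $y^2/2-g(y)$. Informally, $h(0,\sqrt{\lambda t}\,y)\approx\lambda g(y)+\text{const}$.

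For $\gamma\in H^1[0,1]$ with $\gamma(0)=0$, set $S(\gamma):=\frac12\int_0^1\gamma'^2\,ds-g(\gamma(1))$. Set $S:=\infty$ on all other paths. Let $\mathcal V$ consist of the $v\in L^2_+([0,1]\times\mathbb R)$ that are continuous in $y$ and satisfy $\int_0^1\sup_yv(s,y)\,ds<\infty$. Define
$$c(g;z):=\inf\big\{\tfrac12\|v\|^2: v\in\mathcal V,\ S(\gamma)+v[\gamma]\ge z\text{ for all }\gamma\big\}. \tag{1.2}$$

**Theorem 1.1.**

(a) *There is a universal constant $C$ such that, for all $Z_0$, all $t>0$ and all $\lambda\ge\tau$,*
$$\Phi\big(\lambda-C\sqrt{\lambda\tau}\big)\ \le\ -\log\mathbb P[H\le-\lambda]\ \le\ \Phi\big(\lambda+C\sqrt{\lambda\tau}\big).$$

(b) *If $\lambda/\tau\to\infty$ and $\lambda\sqrt t/\|m\|^2\to0$, then $-\log\mathbb P[H\le-\lambda]\sim\lambda^2/(2\|m\|^2)$.*

(c) *If $\lambda/\max(1,t)\to\infty$ and the data have profile $g$, then $c(g;1)\in(0,\infty)$ and*
$$-\log\mathbb P[H\le-\lambda]\sim c(g;1)\,\lambda^{5/2}t^{-1/2}.$$

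The constant is explicit for parabolic profiles. For $b\in(-1,\infty)$, choose $\varphi$ with $\varphi^2\in(-\infty,4\pi^2)$ such that
$$b=-\frac{\sin\varphi\,(\varphi-\sin\varphi)}{(1-\cos\varphi)^2},\qquad\text{and set}\qquad c_b:=\frac8{15}\Big(\frac{2(\varphi-\sin\varphi)}{\varphi^3}\Big)^{1/2}. \tag{1.3}$$
Such a $\varphi$ exists because the expression for $b$ is continuous in $\varphi^2$, with limits $-1$ and $\infty$ at the two ends. For $b=\infty$ take $\varphi=2\pi$. In particular $c_0=\frac{8\sqrt2}{15\pi}$ and $c_\infty=\frac{4\sqrt2}{15\pi}$.

**Theorem 1.2.**

(a) *Let $Z_0=e^{-bx^2/(2t)}dx$ with $b>-1$, or let $Z_0=\delta_0$ and $b=\infty$. For all $t>0$ and $\lambda\ge\max(1,t)$,*
$$\big|\log\mathbb P[H\le-\lambda]+c_b\lambda^{5/2}t^{-1/2}\big|\le C(b)\,\lambda^2\max(1,t^{-1/2}).$$

(b) *Fix $t$ and $Z_0$. Suppose $x^{-2}\log Z_0([x,x+1])\to-\kappa/2$ as $|x|\to\infty$, with $\kappa\in(-1/t,\infty]$. Then, as $\lambda\to\infty$,*
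$$-\log\mathbb P[h(t,0)\le-\lambda]\sim c_{\kappa t}\,\lambda^{5/2}t^{-1/2}.$$

(c) *Let $h(0,\cdot)$ be a two-sided Brownian motion of fixed positive variance, independent of $\xi$. If $\lambda/\max(1,t)\to\infty$, then*
$$-\log\mathbb P[h(t,0)\le-\lambda]\sim\tfrac{4\sqrt2}{15\pi}\,\lambda^{5/2}t^{-1/2}.$$

**Remark 1.3.** For the narrow wedge at time $2t$, Brownian scaling shows that $t^{1/2}\Phi(\lambda)$ is the lower-tail rate of [LT21]. Letting $t\to0$ in Theorem 1.1(a) therefore recovers their lower-tail LDP. Parts (b) and (c) turn their iterated limits into joint limits and allow general data. The case $b=0$ of Theorem 1.2(a) adds an error bound and uniformity in $t$ to [Pu26, Theorem 1.2]. For the narrow wedge with $t$ bounded below, [CCR22] remains more precise.

**Remark 1.4.** The range $\lambda\gg\tau$ is optimal. When $t\to0$, the depth $t^{1/4}$ is that of the typical Gaussian fluctuations [ACQ11]. For the narrow wedge with $t=2T$ and $\lambda=zT$, the rate function of [Tsa22] gives
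$$-\lim_{T\to\infty}T^{-2}\log\mathbb P[H\le-zT]=\tfrac4{15\pi}z^{5/2}-\tfrac1{2\pi^2}z^2+O(z^{3/2})\qquad(z\to\infty).$$
On the other hand, $\Phi(zT)\ge\frac4{15\pi}z^{5/2}T^2$ by (4.4) below. Thus the WNT is no longer exact when $\lambda\asymp t$. The same comparison shows that, for large $t$, the shift $\sqrt{\lambda\tau}$ on the left of Theorem 1.1(a) has the best possible order.

**Remark 1.5.** We do not treat the upper tail. We also do not identify the rate for general data when $\lambda\asymp t\to\infty$.

### 1.1. The physics predictions

The WNT assumes that a rare event is produced by a deterministic deviation $-w$ of the noise, at cost $\frac12\|w\|^2$. The works [KK09, MKV16, KMS16] derived the $\frac52$ law in this way and argued that it persists at all times, far enough into the tail. Concave parabolic data were treated in [KMS16], and Brownian data in [JKM16, KLD17]. The obstacle to a proof is that the noise is not small when $t\gtrsim1$, so the Freidlin–Wentzell LDP does not apply.

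### 1.2. The method

The noise is weak on short time intervals, whatever the value of $t$. Let $G$ be the Green's function of the SHE. For $q=(s,x;s',x')$ with $0\le s<s'\le t$, set
$$\delta:=s'-s,\qquad W_q:=G(s,x;s',x')/p(\delta,x'-x).$$
Let $\mathbf E_q$ denote expectation for a Brownian bridge from $(s,x)$ to $(s',x')$. The main step says that conditioning on any event lowers all the short pieces, on average, by no more than a single deterministic potential does.

**Proposition 1.6.** *There is a universal $C$ with the following property. For every event $A$ of positive probability there is $w\in L^2_+$ such that $\frac12\|w\|^2\le-\log\mathbb P[A]$ and, for all $q$ with $\delta\le1$,*
$$\mathbb E[\log W_q\mid A]\ge-C\sqrt\delta-(1+C\sqrt\delta)\,\mathbf E_qw[B].$$

Chaining this bound over a partition of $[0,t]$ gives a time-discretized version of the constraint in (1.1). We then smooth $w$ in space and remove the discretization, uniformly in the data. The opposite inequality follows from a shift of the noise.

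### 1.3. Literature on the tools

Convexity in the noise has long been combined with Gaussian concentration to bound lower tails. The idea goes back to Talagrand, and was used for polymers in [CH02] and for the SHE in [MF14]. Lower deviations of general convex functions are studied in [BG99, PV18]. Our proof of Proposition 1.6 uses the familiar combination of a transport coupling with a tangent plane, applied pointwise in spacetime.

Three further steps have close precedents. Shifting the noise and using the first moment is how [Pu26] bounds the flat tail from below. In Section 4.3.1, the completion of the square appears for $b=0$ in [Pu26], and the averaging over geodesics is taken from [LT21].

**Outline.** Section 2 collects estimates on $W_q$ and $\mathsf Z(w)$. Section 3 proves Proposition 1.6 and Theorem 1.1(a). Section 4 proves the remaining statements. Unless stated otherwise, $C$ denotes a universal constant that may change from line to line.

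## 2. Wiener chaos, shifts of the noise, and the function $\mathsf Z(w)$

### 2.1. Wiener chaos

We use the following standard facts; see [AJRS22, Section 2]. The field $W_q$ has a positive, jointly continuous version. It depends only on the noise in $[s,s']\times\mathbb R$, and its one-point law depends only on $\delta$. The Green's function satisfies the Chapman–Kolmogorov identity, and $Z(t,0)=\int G(0,y;t,0)Z_0(dy)$. Finally,
$$W_q=1+\sum_{n\ge1}I_n(k_n),\qquad \mathbb E\,I_n(k_n)^2=\|k_n\|^2=\frac{\sqrt\pi\,\delta^{n/2}}{2^n\,\Gamma(\frac{n+1}2)}. \tag{2.1}$$
Here $I_n$ is the time-ordered Wiener integral and $k_n$ is the $n$-point density of the bridge.

For $\rho\in L^2$, let $\mathcal E(\rho):=\exp(\xi(\rho)-\frac12\|\rho\|^2)$. From (2.1) and the Cauchy–Schwarz inequality,
$$\mathbb E[W_q\mathcal E(\rho)]=\mathbf E_qe^{\rho[B]}, \tag{2.2}$$
$$\mathbf E_qw[B]\le\delta^{1/4}\|w\|,\qquad \mathbf E_q\big(w[B]^2\big)\le C\sqrt\delta\,\|w\|^2. \tag{2.3}$$
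Given a partition of $[0,t]$ into intervals $I=[s,s']$, put $q_I:=(s,B(s);s',B(s'))$. The Chapman–Kolmogorov identity then reads
$$e^H=\mathbf E\prod_IW_{q_I}. \tag{2.4}$$

**Lemma 2.1.** *If $\delta\le1$, then $\mathbb EW_q^{\pm4}\le1+C\sqrt\delta$ and $\mathbb E\log W_q\ge-C\sqrt\delta$.*

*Proof.* The variable $W:=W_{(0,0;1,0)}$ has negative moments of all orders [MF14]. By scaling, $W_q$ has the law of the variable obtained from $W$ by multiplying its $n$-th chaos by $\delta^{n/4}$. This operation is an Ornstein–Uhlenbeck operator. By Jensen's inequality, the negative moments of $W_q$ are therefore at most those of $W$.

The hypercontractive bound $\|I_n\|_{L^4}\le3^{n/2}\|I_n\|_{L^2}$ and (2.1) give $\|W_q-1\|_{L^4}\le C\delta^{1/4}$. For $j\in\{4,-1,-4\}$ and $x>0$ we have
$$|x^j-1-j(x-1)|\le C(x-1)^2(1+x^{j-2}).$$
Since $\mathbb EW_q=1$, Cauchy–Schwarz yields $\mathbb EW_q^j\le1+C\sqrt\delta$. The last claim follows from $\log x\ge1-1/x$. ∎

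### 2.2. Shifts of the noise

**Lemma 2.2.** (a) *Let $P'$ be the translate of a Gaussian measure $P$ by a vector of Cameron–Martin norm $r$. For every event $A$,*
$$\sqrt{-2\log P[A]}\le r+\sqrt{-2\log P'[A]}.$$

(b) *Let $w\in L^2_+$ and $d\mathbb P'=\mathcal E(-w)\,d\mathbb P$. Under $\mathbb P'$, the mean of $e^H$ is $\mathsf Z(w)$. If $t\le1$, its variance is at most $C\sqrt t$.*

*Proof.* (a) Hölder's inequality gives $P'[A]\le P[A]^{1/(1+u)}e^{r^2/(2u)}$ for all $u>0$. Optimize over $u$.

(b) Under $\mathbb P'$, the field $\xi':=\xi+w$ is a white noise, and $W_q$ is square integrable. By (2.2),
$$\mathbb E'\big[W_qe^{\xi'(\rho)-\|\rho\|^2/2}\big]=\mathbb E[W_q\mathcal E(\rho-w)]=\mathbf E_q\big[e^{-w[B]}e^{\rho[B]}\big].$$
Taking $\rho=0$ gives the mean. Expanding in $\rho$ shows that the $n$-th chaos kernel of $W_q$ with respect to $\xi'$ lies between $0$ and $k_n$. Hence $\mathrm{Var}'\,W_q\le\mathrm{Var}\,W_q\le C\sqrt t$. Since $e^H$ is an average of the variables $W_{(0,y;t,0)}$, it satisfies the same bound. ∎

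### 2.3. Properties of $\mathsf Z(w)$ and $\Phi$

The function $\Phi$ is nondecreasing. It is finite because $\mathsf Z(R\mathbf 1_{\{|y|\le R\}})\to0$ as $R\to\infty$. It is convex, and hence continuous, because $\log\mathsf Z$ is convex.

Among all data, $\Phi$ is smallest for $Z_0=\delta_0$. Indeed, if $\mathsf Z(w)\le e^{-\lambda}$, the same bound holds for the bridge from some fixed starting point. A shear moves that point to $0$ and preserves $\|w\|$.

Next we introduce the smoothing. Let $\theta\in H^1[0,t]$ vanish at $0$ and $t$ and be positive in between. For $w\in L^2_+$, set
$$w^\theta(s,y):=\int_{\mathbb R}w(s,y+\zeta\theta(s))\,\tfrac12e^{-|\zeta|}\,d\zeta .$$
This is a convolution in $y$ with a two-sided exponential density. Therefore
$$\|w^\theta\|\le\|w\|,\qquad w^\theta(s,y')\le e^{|y-y'|/\theta(s)}\,w^\theta(s,y). \tag{2.5}$$
Given a partition, let $\mathcal G$ be the $\sigma$-field generated by $B$ at the partition points. Define the discretized functional
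$$\mathsf Z_{\mathcal G}(w):=\mathbf E\exp\big(-\mathbf E[w[B]\mid\mathcal G]\big).$$

**Lemma 2.3.** *We have $\mathsf Z(w^\theta)\le e^{\int\theta'^2}\mathsf Z(w)$. If $\theta$ is linear on each interval of the partition, the same bound holds for $\mathsf Z_{\mathcal G}$.*

*Proof.* Let $U_w(B)$ denote $w[B]$ in the first case and $\mathbf E[w[B]\mid\mathcal G]$ in the second. In both cases, the average of $U_w(B+\zeta\theta)$ against $\frac12e^{-|\zeta|}d\zeta$ equals $U_{w^\theta}(B)$. In the second case this holds because a bridge plus a linear function is again a bridge.

By the Cameron–Martin theorem, for every $\zeta$,
$$\mathbf Ee^{-U_w(B)}=\mathbf E\exp\Big(-U_w(B+\zeta\theta)-\zeta\int\theta'\,dB-\frac{\zeta^2}2\int\theta'^2\Big).$$
Average over $\zeta$, which has mean $0$ and variance $2$, and apply Jensen's inequality. ∎

## 3. Comparison with the weak noise theory

### 3.1. Proof of Proposition 1.6

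Fix an orthonormal basis $(e_j)$ of $L^2([0,t]\times\mathbb R)$ consisting of bounded functions. Let $\mathcal F_n$ be generated by $\xi^n:=(\xi(e_1),\dots,\xi(e_n))$.

Talagrand's inequality [Tal96] states that a law on $\mathbb R^n$ with relative entropy $D$ with respect to the standard Gaussian can be coupled to it with mean square distance at most $2D$. The law of $\xi^n$ given $A$ has density at most $1/\mathbb P[A]$, so $D\le-\log\mathbb P[A]$. Let $(X,Y)$ be the resulting coupling, where $X$ is standard Gaussian and $Y$ has the conditional law. Define
$$V(r,y):=\sum_{j\le n}(Y_j-X_j)e_j(r,y),\qquad w_n(r,y):=\big(\mathbb E\,V(r,y)^2\big)^{1/2}.$$
Then $\|w_n\|^2=\mathbb E|X-Y|^2\le-2\log\mathbb P[A]$. Along a subsequence, $w_n$ converges weakly to some $w\in L^2_+$ that obeys the same bound. This construction does not involve $q$.

Now fix $q$ with $\delta\le1$. For $\mathbf x\in\mathbb R^n$, set
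$$F_{\mathbf x}:=\exp\sum_{j\le n}\big(\mathbf x_je_j[B]-\tfrac12e_j[B]^2\big),\qquad f(\mathbf x):=\mathbf E_qF_{\mathbf x},\qquad f_{r,y}(\mathbf x):=\mathbf E_q[F_{\mathbf x}\mid B(r)=y].$$
We claim that
$$f(\xi^n)=\mathbb E[W_q\mid\mathcal F_n],\qquad f_{r,y}(\xi^n)=\mathbb E\big[W_{(s,x;r,y)}W_{(r,y;s',x')}\mid\mathcal F_n\big]. \tag{3.1}$$
To check this, test against $\mathcal E(\rho)$ for $\rho\in\mathrm{span}(e_1,\dots,e_n)$. These variables span a dense subspace of $L^2(\mathcal F_n)$. By (2.2), both sides of the first identity give $\mathbf E_qe^{\rho[B]}$. The two factors in the second identity are independent, so both of its sides give $\mathbf E_q[e^{\rho[B]}\mid B(r)=y]$.

From (3.1), Jensen's inequality and Lemma 2.1, we obtain
$$\mathbb E\log f(X)\ge-C\sqrt\delta,\qquad \Big\|\frac{f_{r,y}(X)}{f(X)}\Big\|_{L^2}\le\|f_{r,y}(X)\|_{L^4}\,\|1/f(X)\|_{L^4}\le1+C\sqrt\delta .$$
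The function $\log f$ is smooth and convex, so it lies above its tangent plane at $X$:
$$\log f(Y)\ge\log f(X)+\int_s^{s'}\!\!\int_{\mathbb R}k_1(r,y)\,\frac{f_{r,y}(X)}{f(X)}\,V(r,y)\,dy\,dr .$$
Take expectations, and apply Cauchy–Schwarz separately at each $(r,y)$. This gives
$$\mathbb E\big[\log\mathbb E[W_q\mid\mathcal F_n]\ \big|\ A\big]\ge-C\sqrt\delta-(1+C\sqrt\delta)\langle k_1,w_n\rangle .$$
The variables $\log\mathbb E[W_q\mid\mathcal F_n]$ converge almost surely to $\log W_q$. They are bounded in $L^2$ by Lemma 2.1, so they also converge in $L^1$. Since $k_1\in L^2$, we have $\langle k_1,w_n\rangle\to\langle k_1,w\rangle=\mathbf E_qw[B]$ along the subsequence. ∎

### 3.2. The left inequality in Theorem 1.1(a)

Set
$$A:=\{H\le-\lambda\},\qquad \eta:=\sqrt{\tau/\lambda},\qquad \Delta:=\sqrt{\lambda\tau}=\eta\lambda=\tau/\eta .$$
We will repeatedly use
$$t\le\tau^j\qquad(j=1,2,3,4). \tag{3.2}$$
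We may assume $\mathbb P[A]>0$. We may also assume that $\eta$ is below a small universal constant, since otherwise $\lambda-C\Delta\le0$ for large $C$.

Let $w$ be given by Proposition 1.6. It suffices to find $\tilde w\in L^2_+$ with
$$\|\tilde w\|\le\|w\|,\qquad \mathsf Z(\tilde w)\le e^{-\lambda+C\Delta}. \tag{3.3}$$

#### 3.2.1. The partition

Let $N:=\lceil\Delta^2/t\rceil$. By (3.2), $\Delta^2/t\ge1$, so $N\le2\Delta^2/t$. For $k\ge N$, set $u_k:=\frac t2(N/k)^3$. Choose $K>N$ so large that
$$u_K\le t/N,\qquad 2u_K^{1/4}\|w\|\le\Delta .$$
Partition $[0,t]$ at the points $u_k$ and $t-u_k$, for $N\le k\le K$. Call every interval other than $[0,u_K]$ and $[t-u_K,t]$ *inner*. Since $u_k-u_{k+1}\asymp tN^3k^{-4}$,
$$\max_I|I|\le Ct/N\le C\eta^2\le1,\qquad \sum_I\sqrt{|I|}\le C\sqrt{tN}\le C\Delta . \tag{3.4}$$

Let $\theta$ be linear on each interval, with $\theta(0)=\theta(t)=0$ and $\theta(u_k)=\theta(t-u_k)=\sqrt{\Delta t}\,(N/k)^2$. Then
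$$\int_0^t\theta'^2\le C\Delta N\sum_{k\ge N}k^{-2}+4\Delta N/K\le C\Delta . \tag{3.5}$$
On each inner interval,
$$\frac{|I|}{\min_I\theta^2}\le\frac C{\Delta N}\le\frac{Ct}{\Delta^3}=:\sigma^2 .$$
By (3.2) we have $\sigma^2\le C\eta^3$, $\sigma^2\lambda\le C\eta$ and $\sigma^2/\Delta\le C\eta^4$. With $\Lambda:=\lambda+1/\Delta$, it follows that
$$\sigma+\sigma^2\Lambda\le C\eta . \tag{3.6}$$

#### 3.2.2. The discretized constraint

Let $Q(B):=\sum_I\log W_{q_I}$. By (2.4), $\mathbf Ee^{Q(B)-H}=1$. Also, $H$ is integrable because $\mathbf EQ(B)\le H\le e^H$. Applying Jensen's inequality under $\mathbb P[\,\cdot\mid A]$ for each fixed path gives $\mathbf E\exp\mathbb E[Q(B)-H\mid A]\le1$. Hence, by Proposition 1.6 and (3.4),
$$e^{-\lambda}\ge e^{\mathbb E[H\mid A]}\ge e^{-C\Delta}\,\mathbf E\exp\big(-(1+C\eta)\mathbf E[w[B]\mid\mathcal G]\big)\ge e^{-C\Delta}\,\mathsf Z_{\mathcal G}(w)^{1+C\eta}.$$
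Since $\eta\lambda=\Delta$, we get $\mathsf Z_{\mathcal G}(w)\le e^{-\lambda+C\Delta}$.

Let $w_\circ$ equal $w$ on the inner intervals and $0$ elsewhere. By (2.3) and the choice of $K$, replacing $w$ with $w_\circ$ lowers $\mathbf E[w[B]\mid\mathcal G]$ by at most $\Delta$. Set $\tilde w:=w_\circ^\theta$. Then $\|\tilde w\|\le\|w\|$, and Lemma 2.3 together with (3.5) gives
$$\mathsf Z_{\mathcal G}(\tilde w)\le e^{-\lambda+C\Delta}. \tag{3.7}$$

#### 3.2.3. Removing the discretization

Let $\bar B$ be the linear interpolation of $B$ between the partition points. Set $M_I:=|I|^{-1/2}\sup_I|B-\bar B|$. The $M_I$ are independent of each other and of $\mathcal G$. Each is distributed as the maximum modulus of a standard bridge, so
$$\mathbf Ee^{uM_I}\le e^{C(u+u^2)}\qquad(u\ge0). \tag{3.8}$$

For inner $I$, put $a_I:=\int_I\tilde w(s,\bar B(s))\,ds$, and let $a:=\sum_Ia_I$. These variables are finite and $\mathcal G$-measurable. By (2.5),
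$$\sum_Ia_Ie^{-\sigma M_I}\le\tilde w[B]\le\sum_Ia_Ie^{\sigma M_I}.$$
The upper bound shows that $U:=\mathbf E[\tilde w[B]\mid\mathcal G]$ satisfies $U\le(1+C\eta)a$.

To use the lower bound, set $a_I':=a_I\min(1,\Lambda/a)$. Then $\sum_Ia'_I=\min(a,\Lambda)$ and $\tilde w[B]\ge\sum_Ia_I'(1-\sigma M_I)$. By (3.8) and (3.6),
$$\mathbf E[e^{-\tilde w[B]}\mid\mathcal G]\le\exp\Big(-\sum_Ia'_I\,(1-C\sigma-C\sigma^2\Lambda)\Big)\le e^{-(1-C\eta)\min(U,\Lambda)}.$$
Take expectations and use the concavity of $x\mapsto x^{1-C\eta}$ to get
$$\mathsf Z(\tilde w)\le\big(\mathsf Z_{\mathcal G}(\tilde w)+e^{-\Lambda}\big)^{1-C\eta}.$$
We have $e^{-\Lambda}\le\Delta e^{-\lambda}$. By (3.7), the quantity in parentheses is thus at most $(1+\Delta)e^{-\lambda+C\Delta}$. Using $1+\Delta\le e^\Delta$ and $\eta\lambda=\Delta$, we obtain (3.3). ∎

### 3.3. The right inequality in Theorem 1.1(a)

Keep $A$ and $\Delta$ as above, now for any $\lambda\ge\tau$. Note that $\Delta\ge\tau\ge t^{1/4}$. Let $L\ge2$ be a large universal constant, and take any $w\in L^2_+$ with $\mathsf Z(w)\le e^{-\lambda-2L\Delta}$. We must show that $-\log\mathbb P[A]\le\frac12\|w\|^2$.

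Jensen's inequality and (2.3) give $\lambda+2L\Delta\le t^{1/4}\|w\|$. Put $w':=\frac{\lambda+L\Delta}{\lambda+2L\Delta}\,w$. Using Jensen's inequality once more,
$$\mathsf Z(w')\le e^{-\lambda-L\Delta},\qquad \|w\|-\|w'\|\ge L\Delta t^{-1/4}.$$
Let $d\mathbb P':=\mathcal E(-w')\,d\mathbb P$. By Lemma 2.2(a), it is enough to prove
$$-2\log\mathbb P'[A]\le L^2\Delta^2t^{-1/2}. \tag{3.9}$$
The right side of (3.9) is at least $4$.

Lemma 2.2(b) and Markov's inequality give $\mathbb P'[A^c]\le e^{-L\Delta}$. Hence $-2\log\mathbb P'[A]\le2/(L\Delta)$. This proves (3.9) when $L\Delta\ge1$. It also proves (3.9) when $\lambda\ge1$, because then $\Delta^3\ge\tau^{3/2}\ge\sqrt t$.

In the remaining case, $t\le\lambda<1$ and $L\Delta<1$. Then $e^{-\lambda}-\mathsf Z(w')\ge L\Delta/6$. By Lemma 2.2(b) and Chebyshev's inequality,
$$\mathbb P'[A^c]\le\frac{C\sqrt t}{L^2\Delta^2}\le\frac C{L^2}\le\frac12$$
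for large $L$. So (3.9) holds in this case too. ∎

## 4. The quadratic and $\frac52$ laws for general data

### 4.1. The Gaussian range, proof of Theorem 1.1(b)

Jensen's inequality gives $\mathsf Z(w)\ge e^{-\|m\|\|w\|}$. Therefore $\Phi(\lambda)\ge\lambda^2/(2\|m\|^2)$.

Conversely, fix $\alpha>1$ and take $w=\alpha\lambda m/\|m\|^2$. By $e^{-x}\le1-x+x^2/2$ for $x\ge0$ and by (2.3),
$$\mathsf Z(w)\le1-\alpha\lambda+C\alpha^2\lambda\cdot\lambda\sqrt t/\|m\|^2 .$$
This is eventually at most $1-\lambda\le e^{-\lambda}$. Letting $\alpha\downarrow1$ gives $\Phi(\lambda)\sim\lambda^2/(2\|m\|^2)$. The same argument applies at depth $(1+o(1))\lambda$, so Theorem 1.1(a) finishes the proof. ∎

### 4.2. The deep tail, proof of Theorem 1.1(c)

Rescale the path and the potential by
$$\Gamma(s):=\frac{B(t-ts)}{\sqrt{\lambda t}},\qquad w\big(t-ts,\sqrt{\lambda t}\,y\big)=\frac\lambda t\,v(s,y).$$
Then $\Phi(z\lambda)=\lambda^{5/2}t^{-1/2}\phi_\lambda(z)$, where
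$$\phi_\lambda(z):=\inf\big\{\tfrac12\|v\|^2: v\ge0,\ \mathbf Ee^{-\lambda v[\Gamma]}\le e^{-z\lambda}\big\}.$$
The path $\Gamma$ is the sum of $s\Gamma(1)$ and an independent standard bridge multiplied by $\lambda^{-1/2}$. By Schilder's theorem and the contraction principle [DZ98], it satisfies an LDP in $C[0,1]$ with speed $\lambda$ and good rate function $S$.

**Lemma 4.1.** *For every $z>0$, $\phi_\lambda(z)\to c(g;z)$.*

*Proof.* The set $\{S\le z\}$ is bounded in $C[0,1]$. Any $v\in\mathcal V$ that equals $z$ on a wide enough strip is thus admissible in (1.2), so $c(g;\cdot)$ is finite. It is convex, and therefore continuous.

Let $v$ be admissible at a level $z'>z$. The map $\gamma\mapsto v[\gamma]$ is bounded and continuous. By Varadhan's lemma, $\mathbf Ee^{-\lambda v[\Gamma]}\le e^{-z\lambda}$ eventually. Letting $z'\downarrow z$ gives $\limsup\phi_\lambda(z)\le c(g;z)$.

For the converse, pass to a subsequence that realizes the lower limit, and take near-minimizers $v_\lambda$. They are bounded in $L^2$, so we may assume that they converge weakly to some $v\ge0$. Then $\frac12\|v\|^2\le\liminf\phi_\lambda(z)$.

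Let $\theta(s):=\varepsilon(s(1-s))^{2/3}$. Both $\int\theta'^2=C\varepsilon^2$ and $\int1/\theta$ are finite. In the rescaled variables, Lemma 2.3 reads
$$\mathbf Ee^{-\lambda v_\lambda^\theta[\Gamma]}\le e^{-\lambda(z-C\varepsilon^2)}. \tag{4.1}$$
We can write $v_\lambda^\theta[\gamma]=\langle v_\lambda,\psi_\gamma\rangle$, where
$$\psi_\gamma(s,y):=\frac{e^{-|y-\gamma(s)|/\theta(s)}}{2\theta(s)},\qquad \int_{\mathbb R}\psi_\gamma(s,y)^2\,dy=\frac1{4\theta(s)} .$$
By dominated convergence, $\gamma\mapsto\psi_\gamma$ is continuous from $C[0,1]$ to $L^2$. The functionals $v^\theta_\lambda[\cdot]$ are therefore equicontinuous, and they converge pointwise to $v^\theta[\cdot]$.

Apply the LDP lower bound to small balls around a path $\gamma$. Together with (4.1), this gives
$$S(\gamma)+v^\theta[\gamma]\ge z-C\varepsilon^2\qquad\text{for all }\gamma .$$
Moreover $v^\theta\in\mathcal V$, since $\sup_yv^\theta(s,y)\le\|v(s,\cdot)\|_{L^2(\mathbb R)}/(2\sqrt{\theta(s)})$ is integrable. Hence $c(g;z-C\varepsilon^2)\le\frac12\|v\|^2$. Now let $\varepsilon\to0$. ∎

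Under the hypotheses of Theorem 1.1(c), we have $\tau/\lambda\to0$. Theorem 1.1(a), Lemma 4.1 and the monotonicity of $\phi_\lambda$ give
$$-\lambda^{-5/2}t^{1/2}\log\mathbb P\big[H\le-(1+o(1))\lambda\big]\longrightarrow c(g;1). \tag{4.2}$$
The limit is at least $c_\infty>0$, by (4.4) below and because $\Phi$ is smallest for the narrow wedge. ∎

### 4.3. Explicit constants, proof of Theorem 1.2

In this subsection $g(y)=-by^2/2$. For $b=\infty$ this means $g(0)=0$ and $g=-\infty$ elsewhere. Constants may now depend on $b$.

#### 4.3.1. The optimal potential

Let $\varphi$ be as in (1.3), and set $\nu:=\frac{15}8c_b$. Define $\ell$ on $[0,1]$ parametrically by
$$s=\frac{\varphi u-\sin\varphi u}{\varphi-\sin\varphi},\qquad \ell=\frac2\nu\cdot\frac{1-\cos\varphi u}{\varphi^2},\qquad u\in[0,1].$$
These expressions are real, and are understood by continuity when $\varphi=0$. Differentiation gives $ds/du=\ell/\nu$ and $\ell'(s)=\nu\varphi\cot(\varphi u/2)$. Consequently
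$$\ell''=-\frac{2\nu}{\ell^2},\qquad \int_0^1\frac\nu\ell\,ds=1,\qquad \ell'(1)=-b\,\ell(1)\ \text{ if }b<\infty .$$
Near $0$ we have $\ell\asymp s^{2/3}$ and $\ell'\asymp s^{-1/3}$. If $b<\infty$, then $\ell>0$ on $(0,1]$. If $b=\infty$, then $\ell>0$ on $(0,1)$ and $\ell(1-s)=\ell(s)$. Set
$$v_*(s,y):=\frac\nu{\ell(s)}\Big(1-\frac{y^2}{\ell(s)^2}\Big)_+ .$$
Then $v_*\in\mathcal V$ and $\frac12\|v_*\|^2=\frac8{15}\nu=c_b$.

**Lemma 4.2.** *We have $S(\gamma)+v_*[\gamma]\ge1$ for all $\gamma$. If $v\in L^2_+$ satisfies $S(\alpha\ell)+v[\alpha\ell]\ge1$ for all $|\alpha|\le1$, then $\|v\|\ge\|v_*\|$. In particular $c(g;1)=c_b$.*

*Proof.* Let $S(\gamma)<\infty$. Drop the positive part in $v_*$ and use the equation for $\ell$ to get
$$\tfrac12\gamma'^2+v_*(s,\gamma)\ge\frac\nu\ell+\frac12\Big(\gamma'-\frac{\ell'}\ell\gamma\Big)^2+\frac12\Big(\frac{\ell'}\ell\gamma^2\Big)'. \tag{4.3}$$
Integrate over $(0,1)$. The boundary term at $0$ vanishes, because $\gamma(s)^2=o(s)$ and $\ell'/\ell=O(1/s)$. The boundary term at $1$ equals $-b\gamma(1)^2/2$ if $b<\infty$, and vanishes like the one at $0$ if $b=\infty$. This proves the first claim, with equality for $\gamma=\alpha\ell$, $|\alpha|\le1$.

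For $v$ as in the statement, it follows that $(v-v_*)[\alpha\ell]\ge0$. The substitution $y=\alpha\ell(s)$ gives
$$\langle v-v_*,v_*\rangle=\nu\int_{-1}^1(1-\alpha^2)\,(v-v_*)[\alpha\ell]\,d\alpha\ge0 .$$
Hence $\|v\|\ge\|v_*\|$. ∎

#### 4.3.2. Parabolic data

For the data in Theorem 1.2(a), $\Gamma$ is a centered Gaussian process with squared Cameron–Martin norm $2\lambda S$. We claim that, for all $\lambda>0$,
$$\Phi\big(\lambda-C\sqrt\lambda\big)\le c_b\lambda^{5/2}t^{-1/2}\le\Phi(\lambda). \tag{4.4}$$

For the right inequality, suppose that $\mathbf Ee^{-\lambda v[\Gamma]}\le e^{-\lambda}$. Put $\bar v(s,y):=\mathbf Ev(s,y+\Gamma(s))$. Shifting $\Gamma$ by $\gamma$ and applying Jensen's inequality gives $S(\gamma)+\bar v[\gamma]\ge1$. By Lemma 4.2, $\|v\|\ge\|\bar v\|\ge\|v_*\|$.

For the left inequality, note that
$$|v_*[\gamma+f]-v_*[\gamma]|\le|f|_*:=2\nu\int_0^1|f|\,\ell^{-2}\,ds .$$
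We have $\mathbf E|\Gamma(s)|\le C\sqrt{s/\lambda}$, and the symmetric bound near $s=1$ when $b=\infty$. Since $s^{1/2-4/3}$ is integrable, $|\Gamma|_*\le C\lambda^{-1/2}$ with probability at least $\frac12$.

By the Gaussian isoperimetric inequality [Bor75], enlarging a set of measure at least $\frac12$ by the Cameron–Martin ball of radius $r$ gives measure at least $1-e^{-r^2/2}$. So for $x\ge0$, with probability at least $1-e^{-x}$, we can write $\Gamma=\gamma+f$ with $\lambda S(\gamma)\le x$ and $|f|_*\le C\lambda^{-1/2}$.

By Lemma 4.2, the variable $R:=\lambda(1-v_*[\Gamma])-C\sqrt\lambda$ therefore exceeds $x$ with probability at most $e^{-x}$. Since $R\le\lambda$, we get $\mathbf Ee^R\le1+\lambda\le e^{\sqrt\lambda}$. Thus $\mathbf Ee^{-\lambda v_*[\Gamma]}\le e^{-\lambda+C\sqrt\lambda}$, which completes the proof of (4.4).

Now let $T:=\max(1,t)$, so that $T\ge\tau$, and let $\lambda\ge T$. Theorem 1.1(a) and (4.4) give
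$$c_b\big(\lambda-C\sqrt{\lambda T}\big)_+^{5/2}\le-\sqrt t\,\log\mathbb P[H\le-\lambda]\le c_b\big(\lambda+C\sqrt{\lambda T}\big)^{5/2}.$$
This proves Theorem 1.2(a).

In Theorem 1.2(b), the law $\mu$ of $B(0)$ satisfies $x^{-2}\log\mu([x,x+1])\to-(\kappa+1/t)/2$. Summing over unit intervals shows that $B(0)/\sqrt{\lambda t}$ satisfies an LDP with rate $(1+\kappa t)y^2/2$. The profile is therefore parabolic, with $b=\kappa t$. Since $h(t,0)-H$ is a fixed constant, (4.2) and Lemma 4.2 give the claim. ∎

#### 4.3.3. Brownian data

Here constants may depend on the variance of the Brownian motion. Write $y=x/\sqrt{\lambda t}$, and set $f(x):=-\lambda^{5/4}\min(|y|,1)$. Consider the deterministic data
$$Z_0^-:=e^{-\lambda^{3/4}}\mathbf 1_{\{|x|\le\sqrt t/\lambda^2\}}\,dx,\qquad Z_0^+:=e^{f(x)+\lambda^{3/4}(1+|y|)}\,dx .$$
We have $p(t,x)\,dx=\sqrt{\lambda/2\pi}\,e^{-\lambda y^2/2}\,dy$. Hence both data satisfy $\log\mathbb EZ^\pm(t,0)=o(\lambda)$. For fixed $d\in(0,1)$, the region $|y|\ge d$ contributes at most $e^{-d\lambda^{5/4}+o(\lambda)}$ to this mean. Both data thus have the profile $b=\infty$, and (4.2) gives
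$$-\log\mathbb P[h^\pm(t,0)\le-\lambda]\sim c_\infty\lambda^{5/2}t^{-1/2}. \tag{4.5}$$

The solution is increasing in $Z_0$, and $Z_0$ is independent of $\xi$. Therefore
$$\mathbb P[Z_0\le Z_0^+]\;\mathbb P[h^+(t,0)\le-\lambda]\le\mathbb P[h(t,0)\le-\lambda]\le\mathbb P[h^-(t,0)\le-\lambda]+\mathbb P[Z_0\not\ge Z_0^-].$$
By the reflection principle, the last term is at most $2\exp(-\lambda^{7/2}/(C\sqrt t))$. This is negligible compared with the probabilities in (4.5).

It remains to bound $\mathbb P[Z_0\le Z_0^+]$ from below. The Brownian motion stays below $\lambda^{3/4}(1+|y|)$ on all of $\mathbb R$ with probability at least $1-2\exp(-\lambda/(C\sqrt t))$, which tends to $1$. Also $\int f'^2\,dx=2\lambda^2/\sqrt t$. Lemma 2.2(a), applied to the shift by $f$, yields
$$-\log\mathbb P[Z_0\le Z_0^+]\le C\big(1+\lambda^2/\sqrt t\big)=o\big(\lambda^{5/2}t^{-1/2}\big).$$
Together with (4.5), this proves Theorem 1.2(c). ∎

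## References

[ACQ11] G. Amir, I. Corwin, J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Comm. Pure Appl. Math.* 64, 2011.

[AJRS22] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.

[BG99] S. Bobkov, F. Götze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. *J. Funct. Anal.* 163, 1999.

[Bor75] C. Borell. The Brunn–Minkowski inequality in Gauss space. *Invent. Math.* 30, 1975.

[CC22] M. Cafasso, T. Claeys. A Riemann–Hilbert approach to the lower tail of the KPZ equation. arXiv:1910.02493.

[CCR22] C. Charlier, T. Claeys, G. Ruzza. Uniform tail asymptotics for Airy kernel determinant solutions to KdV and for the narrow wedge solution to KPZ. arXiv:2111.14569.

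[CG20a] I. Corwin, P. Ghosal. Lower tail of the KPZ equation. *Duke Math. J.* 169, 2020.

[CG20b] I. Corwin, P. Ghosal. KPZ equation tails for general initial data. *Electron. J. Probab.* 25, 2020.

[CH02] P. Carmona, Y. Hu. On the partition function of a directed polymer in a Gaussian random environment. *Probab. Theory Related Fields* 124, 2002.

[DZ98] A. Dembo, O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.

[GLLT23] P. Y. Gaudreau Lamarre, Y. Lin, L.-C. Tsai. KPZ equation with a small noise, deep upper tail and limit shape. arXiv:2106.13313.

[JKM16] M. Janas, A. Kamenev, B. Meerson. Dynamical phase transition in large-deviation statistics of the Kardar–Parisi–Zhang equation. *Phys. Rev. E* 94, 2016.

[KK09] I. Kolokolov, S. Korshunov. Explicit solution of the optimal fluctuation problem for an elastic string in a random medium. *Phys. Rev. E* 80, 2009.

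[KLD17] A. Krajenbrink, P. Le Doussal. Exact short-time height distribution in the one-dimensional Kardar–Parisi–Zhang equation with Brownian initial condition. *Phys. Rev. E* 96, 2017.

[KMS16] A. Kamenev, B. Meerson, P. Sasorov. Short-time height distribution in the one-dimensional Kardar–Parisi–Zhang equation: starting from a parabola. *Phys. Rev. E* 94, 2016.

[LT21] Y. Lin, L.-C. Tsai. Short time large deviations of the KPZ equation. arXiv:2009.10787.

[LT22] Y. Lin, L.-C. Tsai. A lower-tail limit in the weak noise theory. arXiv:2210.05629.

[MF14] G. Moreno Flores. On the (strict) positivity of solutions of the stochastic heat equation. *Ann. Probab.* 42, 2014.

[MKV16] B. Meerson, E. Katzav, A. Vilenkin. Large deviations of surface height in the Kardar–Parisi–Zhang equation. *Phys. Rev. Lett.* 116, 2016.

[Pu26] F. Pu. Spatial minimum of the stochastic heat equation with flat initial data. arXiv:2612.01117.

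[PV18] G. Paouris, P. Valettas. A Gaussian small deviation inequality for convex functions. *Ann. Probab.* 46, 2018.

[Tal96] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6, 1996.

[Tsa22] L.-C. Tsai. Exact lower tail large deviations of the KPZ equation. arXiv:1809.03410.

[Tsa23] L.-C. Tsai. Integrability in the weak noise theory. arXiv:2204.00614.
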